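\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Fredholm methods in the theory of commutative division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{Mathematics Subject Classification (2020):} 46H70, 17A35, 47A53, 46B03}
\footnotetext{\emph{Keywords:} Commutative division algebras, Hopf's theorem, Fredholm theory}}

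\begin{abstract}
A commutative real division algebra has dimension at most $2$ if it is finite-dimensional (Hopf), or if it is normed and associative (Gelfand--Mazur). We show that the natural common generalization of these theorems is false: for $1<p<\infty$, the space $\ell_p$ carries a bounded commutative product, with a unit, for which multiplication by every nonzero vector is invertible. The proof combines the continuity of the Fredholm index with a finite-dimensional construction based on Clifford modules. We then prove that Hopf's theorem does extend to unital normed algebras satisfying $\|ab\|\geqslant\delta\|a\|\|b\|$. Finally, we answer the Gelfand--Mazur question for nonassociative complex algebras, by building a normed complex division algebra of infinite dimension.
\end{abstract}

\section{Introduction}

Throughout, an \textit{algebra} is a nonzero vector space with a bilinear product, not assumed to be associative. Scalars are real unless the contrary is stated. We write $L_a(b)=ab$ and $R_a(b)=ba$. A \textit{division algebra} is an algebra in which $L_a$ and $R_a$ are bijective for all $a\neq0$. An algebra is \textit{normed} if it is equipped with a norm satisfying $\|ab\|\leqslant\|a\|\|b\|$. Any bounded product satisfies this inequality once the norm is multiplied by a constant.

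\smallskip

Two classical results, due to H. Hopf \cite{Hopf} and to S. Mazur and I. Gelfand (see \cite{CR}), bound the size of a commutative division algebra.

\begin{thm}\label{thm:classical}
A commutative division algebra has dimension at most $2$ if it is finite-dimensional, or if it is normed and associative.
\end{thm}

Hopf's proof makes no use of associativity. It rests on the fact that $x\mapsto x^2$ is a local diffeomorphism away from $0$, and this remains true in complete normed algebras. One is thus led to the following question.

\begin{question}\label{q:Hopf}
Does every complete normed commutative division algebra have dimension at most $2$?
\end{question}

A positive answer would follow from Hopf's theorem and from the conjecture, going back to F. B. Wright \cite{Wright}, that normed division algebras are finite-dimensional; see \cite{CR,Kemmoun,Rochdi} for partial results. K. Urbanik and Wright \cite{UW} proved that a commutative algebra with a multiplicative norm has dimension at most $2$. In the other direction, J. A. Cuenca \cite{Cuenca} and \'A. Rodr\'iguez \cite{Rodriguez} built infinite-dimensional complete normed algebras in which $L_a$ is bijective for all $a\neq0$. Their examples are not commutative, and division is possible on one side only.

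Our main result answers Question \ref{q:Hopf} negatively. In particular, commutativity is not enough to make Wright's conjecture true.

\begin{thm}\label{thm:main}
For every $1<p<\infty$, there is a bounded commutative product on $\ell_p$ making it a division algebra with a unit.
\end{thm}

The passage to infinite dimension relies on Fredholm theory, with which N. de Rancourt \cite{dR} removed spectral theory from the study of hereditarily indecomposable spaces. He observed that a segment joining two semi-Fredholm operators with different indices has to contain an infinitely singular operator. We build a product for which each $L_a$ with $a\neq0$ is a compact perturbation of an operator of index $0$. The index of $L_a$ is then $0$, and surjectivity becomes a consequence of injectivity. The remaining task is to remove zero divisors. Theorem \ref{thm:classical} forbids doing this at once in finite dimension, so we push them further and further along a sequence of finite-dimensional algebras.

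De Rancourt's observation helps to show that no example can be uniform. Algebras satisfying the inequality below are called \textit{nearly absolute-valued} in \cite{KRR}.

\begin{thm}\label{thm:quant}
Let $X$ be a normed algebra with a unit. Suppose that there is $\delta>0$ such that $\|ab\|\geqslant\delta\|a\|\|b\|$ for all $a,b\in X$. Then the completion of $X$ is a division algebra and is isomorphic, as a Banach space, to a Hilbert space. If $X$ is commutative, then $\dim X\leqslant2$.
\end{thm}

Over the complex field, A. Kaidi proved in 1977 that the only complete normed division algebra is $\C$. Whether completeness is needed was left open (see \cite[Introduction]{Kemmoun}). We show that it is.

\begin{thm}\label{thm:complex}
There is an infinite-dimensional commutative normed complex division algebra.
\end{thm}

Section \ref{sec:Fredholm} collects the tools we need. In section \ref{sec:main}, Theorem \ref{thm:main} is deduced from an extension result for finite-dimensional algebras. That result is proved in section \ref{sec:extension}, using two homotopy lemmas from section \ref{sec:homotopy}. Theorems \ref{thm:quant} and \ref{thm:complex} are proved in sections \ref{sec:quant} and \ref{sec:complex}.

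\section{Fredholm theory and Clifford pencils}\label{sec:Fredholm}

Let $X$ be a Banach space and $\cL(X)$ the space of bounded operators on $X$. An operator $T\in\cL(X)$ is an \textit{into isomorphism} if it is bounded below. It is \textit{finitely singular} if it has closed range and finite-dimensional kernel, and \textit{infinitely singular} otherwise. A finitely singular operator has an index $\ind(T)=\dim\ker T-\operatorname{codim}T(X)\in\Z\cup\{-\infty\}$. The following is standard \cite[Chapter IV, \S5]{Kato}.

\begin{thm}\label{thm:index}
The finitely singular operators form an open subset of $\cL(X)$, on which the index is locally constant. This set and the index are invariant under compact perturbations.
\end{thm}

We shall use the argument of \cite[Lemma 3.2]{dR} in the following form.

\begin{lem}\label{lem:segment}
Let $\mathcal S$ be a linear subspace of $\cL(X)$ whose nonzero elements are injective and finitely singular. If one of them has index $0$, then all of them are invertible.
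\end{lem}

\begin{proof}
Let $S,T\in\mathcal S$ be nonzero, with $\ind(S)=0$. If $T$ is a multiple of $S$, then $\ind(T)=0$. Otherwise, the segment $[S,T]$ avoids $0$, so it consists of finitely singular operators, and $\ind(T)=0$ by Theorem \ref{thm:index}. Being injective, $T$ is onto.
\end{proof}

A \textit{Euclidean space} is a finite-dimensional real Hilbert space. Direct sums and tensor products of such spaces carry their usual Euclidean norms. For a subspace $A$, we denote by $S_A$ its unit sphere, by $P_A$ the orthogonal projection onto $A$, and we write $x_A=P_Ax$.

\begin{defin}
Let $A$ and $E$ be Euclidean spaces. A \textit{Clifford pencil of $A$ on $E$} is a linear map $\gamma\colon A\to\cL(E)$ such that $\|\gamma(a)x\|=\|a\|\|x\|$ for all $a\in A$ and $x\in E$.
\end{defin}

Direct sums of Clifford pencils, and their restrictions to subspaces of $A$, are Clifford pencils. Every $A$ has a \textit{symmetric} Clifford pencil $\sigma$ on a nonzero space, meaning that $\sigma(a)^*=\sigma(a)$ and $\sigma(a)^2=\|a\|^2\Id$. Indeed, given an orthonormal basis $e_1,\dots,e_k$, one may take
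\[
\sigma(e_i)=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\Id_{\R^2}^{\otimes(k-i)}.
\]
Our only input from $K$-theory is the next result.

\begin{thm}[Atiyah--Bott--Shapiro]\label{thm:ABS}
Let $A$ be a nonzero Euclidean space and $f\colon S_A\to\GL_d(\R)$ a continuous map. There is a Clifford pencil $\gamma$ of $A$ such that $f\oplus\gamma$ extends to a continuous map from the closed unit ball of $A$ to the invertible operators.
\end{thm}

Let us explain how to read this in \cite[Theorem 11.5]{ABS}. That theorem implies that every element of $KO(B_A,S_A)$, where $B_A$ is the ball, is the class of a graded Clifford module, hence of a Clifford pencil. (Opposite classes are obtained by reversing the grading.) Choose a pencil $\gamma_0$ whose class is opposite to that of $f$. Then $f\oplus\gamma_0\oplus\Id_{\R^N}$ extends to the ball for all large $N$. Finally, replace $\Id_{\R^N}$ with the restriction to $A$ of a Clifford pencil of $A\oplus\R$ on $\R^N$, which is null-homotopic on $S_A$.

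\section{A commutative division algebra}\label{sec:main}

By a \textit{Euclidean algebra} $(X,m)$, we mean a Euclidean space $X$ with a symmetric bilinear map $m\colon X\times X\to X$. No bound on $\|m\|$ is imposed.

\begin{defin}
Let $0<\theta\leqslant1$ and let $A$ be a nonzero subspace of $X$. We say that $(X,m)$ is \textit{$\theta$-regular along $A$} if $m(a,\cdot)$ is invertible whenever $a\neq0$ and $\|a_A\|\geqslant\theta\|a\|$.
\end{defin}

\begin{prop}\label{prop:extension}
Let $(X,m)$ be $\theta$-regular along $A$, and let $M\geqslant1$ and $\eta>0$. There are a Euclidean space $E\neq\{0\}$, a Clifford pencil $\gamma$ of $A$ on $E$, and a symmetric bilinear map $s$ from $X'=X\oplus E$ to itself, such that:
\begin{enumerate}
\item $\|s\|\leqslant40\theta$ and $\|P_Xs\|\leqslant\eta$;
\item with the product
\[
m'(a,b)=m(a_X,b_X)+\gamma(a_A)b_E+\gamma(b_A)a_E+s(a,b),
\]
the algebra $X'$ is $(1/M)$-regular along $X$.
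\end{enumerate}
\end{prop}

We postpone the proof to section \ref{sec:extension}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X_{-1}=X_0=E_0=\R$, and let $m_0=s_0$ be the usual product. We build Euclidean algebras $(X_n,m_n)$, with $X_n=X_{n-1}\oplus E_n$ for $n\geqslant1$, such that $(X_n,m_n)$ is $4^{-n-1}$-regular along $X_{n-1}$. Write $P_n$ for the projection onto $X_n$ and $x_n$ for the component of $x$ in $E_n$.

Once $(X_n,m_n)$ is built, compactness gives $\delta_n>0$ such that
\begin{equation}\label{eq:margin}
\|m_n(a,b)\|\geqslant\delta_n\|a\|\|b\|\quad\text{for }a,b\in X_n\text{ with }\|P_{n-1}a\|\geqslant\|a\|/2.
\end{equation}
For $k\geqslant1$, apply Proposition \ref{prop:extension} to $(X_{k-1},m_{k-1})$, with $A=X_{k-2}$, $\theta=4^{-k}$ and $M=4^{k+1}$. We get $(X_k,m_k)$, a Clifford pencil $\gamma_k$ of $X_{k-2}$ on $E_k$, and a map $s_k$ satisfying
\begin{equation}\label{eq:small}
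\|s_k\|\leqslant40\cdot4^{-k},\qquad\|P_{k-1}s_k\|\leqslant2^{-k}\min_{n<k}\delta_n.
\end{equation}

Let $H$ be the Hilbert sum of the $E_n$, with norm $\|\cdot\|$. For $a,b\in H$, put $ab=D_ab+K_ab$, where
\[
D_ab=\sum_{n\geqslant1}\gamma_n(P_{n-2}a)b_n,\qquad
K_ab=\sum_{n\geqslant1}\gamma_n(P_{n-2}b)a_n+\sum_{n\geqslant0}s_n(P_na,P_nb).
\]
This is a bounded commutative product on $H$. It has no zero divisors. Indeed,
\[
P_n(ab)=m_n(P_na,P_nb)+\sum_{k>n}P_ns_k(P_ka,P_kb).
\]
So if $a$ and $b$ are nonzero, then \eqref{eq:margin} and \eqref{eq:small} give, for $n$ large enough,
\[
\|P_n(ab)\|\geqslant\delta_n\left(\|P_na\|\|P_nb\|-2^{-n}\|a\|\|b\|\right)>0.
\]

Now let $\fX$ be the space of all $x\in H$ for which
\[
\|x\|_\fX=\Big(\sum_{n\geqslant0}(2^n\|x_n\|)^p\Big)^{1/p}<\infty.
\]
It is an $\ell_p$-sum of nonzero Euclidean spaces, hence is isomorphic to $\ell_p$ \cite{Pelczynski}. Since $\|x_n\|\leqslant2^{-n}\|x\|_\fX$, the inclusion $\fX\to H$ is compact. Moreover, $\|x\|_\fX\leqslant2^{n+1}\|x\|$ for $x\in X_n$. Using \eqref{eq:small}, we obtain a constant $C$ such that, for $a,b\in\fX$,
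\[
\|D_ab\|_\fX\leqslant\|a\|\,\|b\|_\fX,\qquad\|K_ab\|_\fX\leqslant C\|a\|_\fX\,\|b\|.
\]
Thus $\fX$ is a subalgebra, its product is bounded, and each $K_a$ is a compact operator on $\fX$.

Let $a\in\fX$ be nonzero, and choose $n_0$ such that $\|P_{n-2}a\|\geqslant\|a\|/2$ for $n>n_0$. The block diagonal operator $D_a$ preserves $X_{n_0}$ and is an automorphism of $\fX\cap X_{n_0}^\perp$. It is therefore finitely singular with index $0$, and so is $L_a=D_a+K_a$. As all these operators $L_a$ are injective, Lemma \ref{lem:segment} shows that $\fX$ is a division algebra.

To get a unit we use Kaplansky's trick. Fix $e\neq0$ and put $a\circ b=(L_e^{-1}a)(L_e^{-1}b)$. This is again a bounded commutative division product, and $e^2$ is a unit for it.
\end{proof}

\section{Homotopy between families of isomorphisms}\label{sec:homotopy}

Let $K=-K$ be a compact subset of a Euclidean space. An \textit{even bundle} on $K$ is a continuous family $(V(a))_{a\in K}$ of subspaces of a fixed Euclidean space, of constant dimension, with $V(-a)=V(a)$. A continuous family of linear maps $f(a)\colon V(a)\to\Lambda(a)$ between even bundles is \textit{odd} if $f(-a)=-f(a)$, and \textit{even} if $f(-a)=f(a)$.

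\begin{lem}\label{lem:stable}
Let $\{0\}\neq A\subseteq X$ be Euclidean spaces, $V$ and $\Lambda$ even bundles on $S_X$, and $f\colon V\to\Lambda$ an odd isomorphism defined on $S_A$. There is a Clifford pencil $\gamma$ of $A$, on some space $Z$, such that $f\oplus\gamma$ extends to an odd isomorphism $V\oplus Z\to\Lambda\oplus Z$ defined on $S_X$.
\end{lem}

\begin{proof}
Since direct sums and restrictions of Clifford pencils are Clifford pencils, induction reduces the statement to the case where $A$ is a hyperplane of $X$. Let $S^+$ be a closed hemisphere bounded by $S_A$. Both bundles are trivial on $S^+$, so $f$ can be seen as a map $S_A\to\GL_d(\R)$. By Theorem \ref{thm:ABS}, some $f\oplus\gamma$ extends to an isomorphism $\Phi$ on $S^+$. On the other hemisphere, put $\Phi(a)=-\Phi(-a)$. The two definitions agree on $S_A$ because $f\oplus\gamma$ is odd.
\end{proof}

Fix $\{0\}\neq A\subseteq X$, $0<\theta\leqslant1$ and $M\geqslant1$. For a Euclidean space $Y\supseteq X$, let
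\[
\Sigma(Y)=\{a\in Y\mid\|a_X\|=1,\ \|a\|\leqslant M\},\qquad
\Sigma_0(Y)=\{a\in\Sigma(Y)\mid\|a_A\|\geqslant\theta\}.
\]

\begin{lem}\label{lem:extend}
Let $V$ and $\Lambda$ be even bundles on $\Sigma(Y)$, and $f\colon V\to\Lambda$ an odd isomorphism defined on $\Sigma_0(Y)$. Suppose that $f_{\restriction S_A}$ extends to an odd isomorphism on $S_X$. Then $f$ extends to an odd isomorphism on $\Sigma(Y)$.
\end{lem}

\begin{proof}
Shrinking $a-a_X$ to $0$ gives a strong deformation retraction of $\Sigma(Y)$ onto $S_X$. Doing this, and then shrinking $a_X-a_A$ to $0$ while normalizing, gives one of $\Sigma_0(Y)$ onto $S_A$. Both consist of odd maps.

Along such a deformation $(h_t)$, with $h_0=\Id$, there are even isomorphisms
\[
\pi_t(a)\colon V(a)\to V(h_t(a)),
\]
continuous in $(t,a)$, and equal to the identity when $t=0$ or when $a$ lies in the retract. To obtain them, compose the orthogonal projections between successive fibres along a fine subdivision of $[0,1]$. The same holds for $\Lambda$. Transporting the given isomorphism on $S_X$ along the first deformation, we get an odd isomorphism $\Phi$ on $\Sigma(Y)$ which agrees with $f$ on $S_A$.

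Now $u=\Phi^{-1}f$ is an even automorphism of $V$ on $\Sigma_0(Y)$, equal to the identity on $S_A$. Using the second deformation, the even automorphisms $\pi_t(a)^{-1}u(h_t(a))\pi_t(a)$ form a path from $u$ to the identity. Hence $u$ is a finite product of even automorphisms $\Id+w_i$ with $\sup_a\|w_i(a)\|\leqslant1/2$. Each $w_i$ extends to an even endomorphism of $V$ on $\Sigma(Y)$ with the same bound: apply Tietze's theorem, symmetrize, compress to $V(a)$, and truncate the norm. So $u$ extends to an even automorphism $\tilde u$ on $\Sigma(Y)$, and $\Phi\tilde u$ extends $f$.
\end{proof}

\section{Extending finite-dimensional algebras}\label{sec:extension}

This section is devoted to the proof of Proposition \ref{prop:extension}. We keep its notation and put
\[
y=8\theta,\qquad\tau=\frac{\theta}{20M}.
\]

The idea is to correct $L_a$ by a large term depending polynomially on $a$. We realize this term as a Schur complement of an operator depending linearly on $a$, a device akin to the linearizations of G. Higman \cite{Higman} and of M. Atiyah and R. Bott \cite{AB}. Commutativity then forces unwanted terms, in which $a$ and $b$ are exchanged. The first step serves to make the dangerous ones small.

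\subsection*{Step 1. Moving the kernels away from $X$}

Choose $N$ with $4^{-N}<\tau$; in particular $4^N>M$. Write $a\odot b=a\otimes b+b\otimes a$, so that $\|a\|\|b\|\leqslant\|a\odot b\|\leqslant2\|a\|\|b\|$.

Let $Y_{-1}=\{0\}$ and $Y_0=X$. For $1\leqslant k\leqslant N$, let $Y_k=Y_{k-1}\oplus U_k$, where $U_k$ is a Euclidean space admitting a Clifford pencil $\gamma_k$ of $A$ and an isometric embedding
\[
J_k\colon(Y_{k-1}\otimes Y_{k-1})\ominus(Y_{k-2}\otimes Y_{k-2})\to U_k.
\]
Put $Y=Y_N$ and $Q_k=P_{Y_k}$. Define a commutative product on $Y$ whose component in $X$ is $m(a_X,b_X)$ and whose component in $U_k$ is
\begin{equation}\label{eq:step1}
\gamma_k(a_A)b_{U_k}+\gamma_k(b_A)a_{U_k}+yJ_k\big(Q_{k-1}a\odot Q_{k-1}b-Q_{k-2}a\odot Q_{k-2}b\big).
\end{equation}
The multiplication operator $L_a$ is block triangular, with diagonal blocks $m(a_X,\cdot)$ and $\gamma_k(a_A)$. It is therefore invertible for $a\in\Sigma_0(Y)$.

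\begin{lem}\label{lem:kernel}
If $a\in\Sigma(Y)$ and $L_ab=0$, then $\|b_X\|\leqslant4^{-N}\|b\|$.
\end{lem}

\begin{proof}
We may assume that $\|b_X\|=1$. Since $m(a_X,b_X)=0$, regularity and commutativity give $\|a_A\|<\theta$ and $\|b_A\|<\theta$. Let $\mu_k=\max(\|Q_ka\|,\|Q_kb\|)$.

The last terms of \eqref{eq:step1}, for the indices $1,\dots,k$, form a vector of norm $y\|Q_{k-1}a\odot Q_{k-1}b\|$. As all the expressions \eqref{eq:step1} vanish, we get
\[
8\theta\|Q_{k-1}a\|\|Q_{k-1}b\|\leqslant\|a_A\|\|Q_kb\|+\|b_A\|\|Q_ka\|\leqslant2\theta\mu_k.
\]
Both norms on the left are at least $1$, so $\mu_k\geqslant4\mu_{k-1}$, and $\mu_N\geqslant4^N$. Since $\|a\|\leqslant M<4^N$, it follows that $\|b\|\geqslant4^N$.
\end{proof}

We deduce that there is an odd polynomial map $c\colon Y\to\cL(Y,X)$ such that
\begin{equation}\label{eq:c}
\|c(a)L_a-P_X\|<\tau\quad\text{for all }a\in\Sigma(Y).
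\end{equation}
Indeed, for $\lambda>0$ let $c_\lambda(a)=P_X(L_a^*L_a+\lambda)^{-1}L_a^*$. Then
\[
P_X-c_\lambda(a)L_a=P_X\,\lambda(L_a^*L_a+\lambda)^{-1}.
\]
If $\|x\|\leqslant1$ and $b=\lambda(L_a^*L_a+\lambda)^{-1}x$, then $\|b\|\leqslant1$ and $\|L_ab\|\leqslant\sqrt\lambda$. By Lemma \ref{lem:kernel} and compactness, $c_\lambda$ satisfies \eqref{eq:c} when $\lambda$ is small. Being odd and continuous, $c_\lambda$ can be approximated uniformly on $\Sigma(Y)$ by odd polynomials.

\subsection*{Step 2. Choosing the correction}

By \eqref{eq:c}, the operators $c(a)L_a$ and $c(a)$ map $Y$ onto $X$. Hence
\[
V(a)=\ker\big(c(a)L_a\big),\qquad\Lambda(a)=\ker c(a)
\]
are even bundles on $\Sigma(Y)$. The restriction $f(a)$ of $L_a$ to $V(a)$ is an odd isomorphism $V\to\Lambda$ on $\Sigma_0(Y)$. Apply Lemma \ref{lem:stable} to $f_{\restriction S_A}$, obtaining a Clifford pencil $\gamma_Z$ of $A$ on a space $Z$. Extend the product to $Y\oplus Z$ by letting its component in $Y$ be $a_Yb_Y$, and its component in $Z$ be
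\[
\gamma_Z(a_A)b_Z+\gamma_Z(b_A)a_Z.
\]
Extend $c$ by the formula $c(a_Y)P_Y$.

On the larger space, \eqref{eq:c} still holds, and $L_a$ is still invertible for $a\in\Sigma_0(Y\oplus Z)$. The two bundles become $V(a_Y)\oplus Z$ and $\Lambda(a_Y)\oplus Z$. For $a\in S_A$, the new map $f(a)$ is the direct sum of the old one and of $\gamma_Z(a)$. So Lemma \ref{lem:extend} applies.

From now on, $Y$, $L_a$, $c$, $V$ and $\Lambda$ denote the enlarged objects, and we abbreviate $\Sigma=\Sigma(Y)$ and $\Sigma_0=\Sigma_0(Y)$. We have found an odd isomorphism $\Phi\colon V\to\Lambda$ on $\Sigma$ which agrees with $L_a$ on $V(a)$ for $a\in\Sigma_0$. Let $W(a)$ be the isometry in the polar decomposition of $\Phi(a)$, extended by $0$ on $V(a)^\perp$. It is odd and continuous in $a$. By compactness, there is $\delta>0$ such that
\begin{equation}\label{eq:positive}
\langle L_av,W(a)v\rangle\geqslant\delta\|v\|^2\quad\text{for }a\in\Sigma_0,\ v\in V(a).
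\end{equation}

We next find an odd polynomial map $T\colon Y\to\cL(Y)$ such that
\begin{equation}\label{eq:T}
c(a)T(a)=0\quad\text{and}\quad\|T(a)-W(a)\|\leqslant1/8\quad\text{for all }a\in\Sigma.
\end{equation}
The even polynomial $\Delta=\det(cc^*)$ is positive on $\Sigma$. There, $\Delta P_\Lambda$ coincides with the even polynomial $\Delta\Id-c^*\operatorname{adj}(cc^*)c$. It suffices to multiply the latter on the right by a good enough odd polynomial approximation of $W/\Delta$.

Multiplying the homogeneous parts of $T$ by powers of $\|a_X\|^2$, we may assume that $T$ is homogeneous of degree $q+1$, with $q\geqslant2$ even. There is then a bilinear map $\Theta\colon Y\times(Y^{\otimes q}\otimes Y)\to Y$ such that
\[
\Theta(a,a^{\otimes q}\otimes x)=T(a)x.
\]

\subsection*{Step 3. Linearizing the correction}

Let $\sigma$ be a symmetric Clifford pencil of $X$ on a space $\Omega$, and let $\omega\in\Omega$ be a unit vector. Let $r$ be a large even integer. All the objects defined so far are independent of $r$. Put
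\[
F_k=Y\otimes\Omega\otimes\Omega\quad(0\leqslant k\leqslant r),\qquad
F_{r+i}=Y^{\otimes i}\otimes F_0\quad(1\leqslant i\leqslant q),
\]
and $X'=Y\oplus F_1\oplus\dots\oplus F_{r+q}$. Let $j\colon Y\to F_0$ be the isometry $x\mapsto x\otimes\omega\otimes\omega$. For $b\in X'$, write $b_k=b_{F_k}$ when $k\geqslant1$, and $b_0=jb_Y$.

For $a\in X'$, define the following operators, which are linear in $a$.
\begin{itemize}
\item On each $F_k$, let $\Gamma(a)$ be $\sigma\big(a_A+\theta(a_X-a_A)\big)$, acting on the second factor $\Omega$.
\item For $1\leqslant k\leqslant r$, let $B_k(a)\colon F_{k-1}\to F_k$ be $\sigma(a_X)$, acting on the first factor $\Omega$.
\item For $k>r$, let $B_k(a)\colon F_{k-1}\to F_k$ be the map $x\mapsto a_Y\otimes x$.
\end{itemize}
Observe that $\Gamma(a)B_k(a)=B_k(a)\Gamma(a)$. Let $\beta(a,b)\in X'$ be given by
\[
\beta(a,b)_{F_k}=\Gamma(a)b_k-yB_k(a)b_{k-1},\qquad
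\beta(a,b)_Y=3^{-r}\,\Theta\big(a_Y,(\Id\otimes j^*)b_{r+q}\big).
\]
The product on $X'$ is
\[
m'(a,b)=L_{a_Y}b_Y+\beta(a,b)+\beta(b,a).
\]

This product has the form required in Proposition \ref{prop:extension}, with $E=X'\ominus X$. The pencil $\gamma$ is the direct sum of the $\gamma_k$, of $\gamma_Z$, and of the restrictions of $\Gamma$ to $A$. The remainder $s$ is the sum of three parts:
\begin{itemize}
\item the terms of \eqref{eq:step1} involving the $J_k$, of total norm at most $2y$;
\item the remaining terms with values in the $F_k$, of total norm at most $2(\theta+y)$, by orthogonality;
\item the terms involving $\Theta$, of total norm at most $2\cdot3^{-r}\|\Theta\|$.
\end{itemize}
Only the third part contributes to $P_Xs$. So condition 1 of the proposition holds for all large $r$. The next lemma gives condition 2 and finishes the proof.

\begin{lem}
For all large even $r$, the operator $m'(a,\cdot)$ is injective whenever $\|a_X\|=1$ and $\|a\|\leqslant M$.
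\end{lem}

\begin{proof}
Suppose that $m'(a,b)=0$, with $a$ as in the statement and $b\neq0$. In what follows, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $r\to\infty$ and are uniform in $a$ and $b$. Note that $a_Y\in\Sigma$. Let
\[
d=\|a_A+\theta(a_X-a_A)\|\in[\theta,1],\qquad g=y/d\leqslant8,\qquad U=\Gamma(a)/d.
\]
Then $U$ is an orthogonal involution. If $\|a_A\|<\theta$, then $d<2\theta$. Thus
\begin{equation}\label{eq:gain}
a_Y\notin\Sigma_0\ \Longrightarrow\ g>4.
\end{equation}

The component in $F_k$ of the equation $m'(a,b)=0$ reads
\begin{equation}\label{eq:recursion}
b_k=gUB_k(a)b_{k-1}-d^{-1}U\nu_k,\qquad\text{where }\nu_k=\Gamma(b)a_k-yB_k(b)a_{k-1}.
\end{equation}
Since $1+y\leqslant9$, we have $\|\nu_k\|\leqslant9M\|b_X\|$ for $k\leqslant r$, and $\|\nu_k\|\leqslant9M\|b_Y\|$ for $k>r$. In particular, $b_Y=0$ would force $b=0$. So we may assume that $\|b_Y\|=1$.

For $k\leqslant r$, the operator $UB_k(a)$ is an orthogonal involution not depending on $k$. As $r$ is even, \eqref{eq:recursion} yields
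\begin{equation}\label{eq:xi}
b_r=g^r(b_0+\xi),\qquad\text{with }\|\xi\|\leqslant\frac{9M}{y}\,\|b_X\|\sum_{k=0}^{r-1}g^{-k}.
\end{equation}
Since $q$ is even and independent of $r$, the next $q$ equations give
\[
b_{r+q}=g^q\,a_Y^{\otimes q}\otimes b_r+O(1).
\]
Write $L$, $c$, $T$, $W$ and $V$ for the values of these objects at $a_Y$. The component in $Y$ of our equation becomes
\begin{equation}\label{eq:effective}
Lb_Y+\kappa\,T(b_Y+j^*\xi)=O(3^{-r}),\qquad\text{where }\kappa=3^{-r}g^{r+q}.
\end{equation}

Suppose first that $g\leqslant2$. By \eqref{eq:xi}, both $\kappa$ and $\kappa\|\xi\|$ are $O(r(2/3)^r)$, so $Lb_Y=o(1)$. But $a_Y\in\Sigma_0$ by \eqref{eq:gain}, and the inverses of the multiplication operators are uniformly bounded on the compact set $\Sigma_0$. This is a contradiction for large $r$.

Suppose now that $g>2$. Applying $c$ to \eqref{eq:effective} and using $cT=0$, we get $cLb_Y=o(1)$. By \eqref{eq:c}, it follows that $\|b_X\|\leqslant\tau+o(1)$. Then \eqref{eq:xi} gives, for large $r$,
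\[
\|\xi\|\leqslant\frac{18M}{y}\big(\tau+o(1)\big)=\frac9{80}+o(1)\leqslant\frac18.
\]
By \eqref{eq:c} again, the nonzero singular values of $cL$ are at least $1-\tau$. So the vector $v=P_Vb_Y$ satisfies $b_Y-v=o(1)$. Using \eqref{eq:T} and $W^*W=P_V$, we find, for large $r$,
\[
\langle T(b_Y+j^*\xi),Wv\rangle\geqslant\|v\|^2-\frac18-\frac18\cdot\frac98\geqslant\frac12.
\]
Taking the inner product of \eqref{eq:effective} with $Wv$ therefore gives
\[
\langle Lv,Wv\rangle+\kappa/2\leqslant o(1).
\]
If $a_Y\in\Sigma_0$, the left-hand side is at least $\delta-o(1)$, by \eqref{eq:positive}. If $a_Y\notin\Sigma_0$, then $\kappa\geqslant(4/3)^r$ by \eqref{eq:gain}, while the first term is bounded. In both cases we reach a contradiction for large $r$.
\end{proof}

\section{A quantitative version of Hopf's theorem}\label{sec:quant}

We now turn to Theorem \ref{thm:quant}. A \textit{bump function} is a nonzero real function with bounded support. A Banach space admitting a bump function with Lipschitz derivative has an equivalent norm with modulus of smoothness of power type $2$ \cite[Section V.3]{DGZ}. It is therefore reflexive and has type $2$.

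\begin{lem}\label{lem:bump}
Let $u\mapsto T_u$ be a bounded linear map from a Banach space $Y$ to the operators between two nonzero Banach spaces. Suppose that $T_u$ is invertible and $\|T_u^{-1}\|\leqslant C/\|u\|$ for all $u\neq0$. Then $Y$ is reflexive and has type $2$.
\end{lem}

\begin{proof}
Fix $u_0\in Y$ and $\ell\in Y^*$ of norm $1$, with $\ell(u_0)=1$. Choose a vector $x$ and a functional $x^*$ such that $h(u)=x^*(T_u^{-1}x)$ satisfies $h(u_0)=1$. The function $h$ tends to $0$ at infinity, and its first two derivatives are bounded on $\{\|u\|\geqslant1/4\}$. Let $\varphi$ be a smooth function supported in $[1/2,2]$, with $\varphi(1)=1$. Then $u\mapsto\varphi(\ell(u))\varphi(h(u))$, extended by $0$ at the origin, is a bump function with bounded second derivative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
The hypotheses pass to the completion, so assume that $X$ is complete. For $a\neq0$, the operators $L_a$ and $R_a$ are into isomorphisms, and both families contain the identity. By Lemma \ref{lem:segment}, $X$ is a division algebra, and $\|L_a^{-1}\|\leqslant(\delta\|a\|)^{-1}$. By Lemma \ref{lem:bump}, $X$ is reflexive and has type $2$.

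For nonzero $f\in X^*$, define $T_f\colon X\to X^*$ by $T_f(a)=f\circ L_a$. Then $\|T_f(a)\|\geqslant\delta\|f\|\|a\|$. If $b\in X$ annihilates the range of $T_f$, then $f\circ R_b=0$, so $b=0$. By reflexivity, $T_f$ is invertible. Lemma \ref{lem:bump} now shows that $X^*$ has type $2$, so $X$ has cotype $2$. By Kwapie\'n's theorem \cite{Kwapien}, a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space.

Finally, suppose that $X$ is commutative. We follow Hopf's covering argument. The map $Q(x)=x^2$ is a local diffeomorphism of $X\setminus\{0\}$ into itself, with derivative $2L_x$, and
\[
\|DQ(x)^{-1}\|\leqslant(2\delta\|x\|)^{-1}\leqslant(2\delta)^{-1}\|Q(x)\|^{-1/2}.
\]
Hence any partial lift of a segment contained in $X\setminus\{0\}$ has bounded speed. By completeness, it extends to a lift of the whole segment. Lifting the radii of an open ball avoiding $0$ shows that this ball is evenly covered, so $Q$ is a covering map. If $\dim X\geqslant3$, then $X\setminus\{0\}$ is connected and simply connected, and $Q$ is injective. This is impossible, since $Q(-x)=Q(x)$.
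\end{proof}

We do not know whether a noncommutative algebra satisfying the hypotheses of Theorem \ref{thm:quant} can be infinite-dimensional.

\section{Complex algebras}\label{sec:complex}

The construction of section \ref{sec:main} has no complex counterpart. Indeed, the spectrum of $L_a^{-1}L_b$ is nonempty in a complete complex division algebra, so $b$ is a multiple of $a$. Without completeness, one can instead adjoin solutions of equations freely, as B. H. Neumann \cite{Neumann} did for nonassociative rings. The point is that this can be done with control of the norm.

Call a symmetric bilinear map between complex normed spaces \textit{admissible} if it has norm at most $1$ and no zero divisors. An algebra is admissible if its product is.

\begin{lem}\label{lem:adjoin}
Let $A$ be an admissible algebra, and let $a,z\in A$ with $a\neq0$. Then $A$ is isometrically a subalgebra of an admissible algebra containing an element $b$ with $ab=z$.
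\end{lem}

\begin{proof}
We may assume that $z\notin aA$. Choose $f\in A^*$ with $f(a)=1$. Let $V=A\oplus_1\C b$, where $\|b\|=1+\|f\|\|z\|$, and let $W=V\oplus_1(A/\C a)\oplus_1\C$. Define a product $V\times V\to W$ by
\[
(x+\lambda b)(x'+\lambda'b)=\big(xx'+f(\lambda'x+\lambda x')z,\ [\lambda'x+\lambda x'],\ \lambda\lambda'\big).
\]
It has norm at most $1$, extends the product of $A$, and satisfies $ab=z$.

Suppose that such a product vanishes. By symmetry we may assume that $\lambda=0$. If $\lambda'=0$, then $xx'=0$, and one factor is zero. If $\lambda'\neq0$, then $x=ta$ for some scalar $t$, and $t(ax'+\lambda'z)=0$. Since $z\notin aA$, we get $t=0$. So this product is admissible.

Next, any admissible map $V\times V\to W$, with $W=V\oplus_1N$, extends to an admissible map
\[
W\times W\to W\oplus_1(V\otimes N)\oplus_1(N\otimes N),
\]
where the algebraic tensor products carry the projective norm. It is given by
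\[
(v+n)(v'+n')=\big(vv',\ v\otimes n'+v'\otimes n,\ \tfrac12(n\otimes n'+n'\otimes n)\big).
\]
The bound on the norm is immediate. If this product vanishes, then $n$ or $n'$ is zero, say $n'$. Then $v'\otimes n=0$ and $vv'=0$, so either $v'=0$ or $v+n=0$. Iterating this extension and taking the union gives the required algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Let $A_0=\C[t]$, with the $\ell_1$-norm of the coefficients. The union of a chain of admissible algebras, with isometric inclusions, is admissible. So, given $A_n$, a transfinite iteration of Lemma \ref{lem:adjoin} produces an admissible algebra $A_{n+1}\supseteq A_n$ in which every equation $ax=z$, with $a,z\in A_n$ and $a\neq0$, has a solution. In $\bigcup_nA_n$, multiplication by any nonzero element is both injective and surjective.
\end{proof}

\end{document}
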